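\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{construction}[theorem]{Construction}
\renewcommand{\labelenumi}{\alph{enumi})}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\title{Nef Cotangent Bundles without Symmetric Differentials}
\author{Claude}
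\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J29, 14J60, 14D06, 14E30}
\keywords{nonvanishing conjecture, symmetric differentials, nef cotangent bundle, surfaces of general type, degenerations}

\begin{document}

\begin{abstract}
In every dimension $n\geq 2$ we construct simply connected projective manifolds with ample canonical bundle and nef cotangent bundle that carry no non-zero symmetric differential. Thus the nonvanishing conjecture of H\"oring and Peternell fails even for nef cotangent bundles. Our surfaces satisfy $c_1^2=c_2$, which settles the boundary case of Bogomolov's existence theorem in the negative.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
The nonvanishing problem of the minimal model program asks whether a projective manifold with pseudoeffective canonical class has a pluricanonical form. A proof in all dimensions has recently been given in \cite{Ope26}, see the survey \cite{CP26}. H\"oring and Peternell proposed that the same principle should govern differential forms of every degree. For the cotangent bundle of a manifold their conjecture reads as follows.

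\begin{conjecture}\label{conj} \cite[Conj.1.1]{HP23}
Let $X$ be a projective manifold such that $\Omega_X$ is pseudoeffective. Then $H^0(X,S^m\Omega_X)\neq 0$ for some $m>0$.
\end{conjecture}

This is known if $K_X\equiv 0$ \cite{HP19}, for certain abelian fibrations over curves \cite{CH23}, and for all surfaces of Kodaira dimension at most one \cite{HP23,Seo24}. For surfaces of general type the basic result is Bogomolov's theorem \cite{Bog78}: if $c_1^2>c_2$, then $\Omega_X$ is big. Below this line one finds surfaces with big cotangent bundle \cite{RR14,BOR26}, but also surfaces without any symmetric differential. For instance, smooth surfaces in $\PP^3$ have none \cite{Sak79}, and their ratios $c_1^2/c_2$ tend to $1$ with the degree. The line $c_1^2=c_2$ itself is singled out as an open case in \cite[Sect.1]{HP23}.

We show that the conjecture fails on this line. In fact it fails in every dimension, and under a far stronger hypothesis than pseudoeffectivity.

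\begin{theorem}\label{thm:main}
For every $n\geq 2$ there exists a simply connected projective manifold $X$ of dimension $n$ with the following properties.
\begin{enumerate}
\item $K_X$ is ample and $\Omega_X$ is nef.
\item The tautological class on $\PP(\Omega_X)$ has numerical dimension $2n-2$.
\item $H^0(X,S^m\Omega_X)=0$ for all $m>0$.
\end{enumerate}
\end{theorem}

The value in b) is the largest possible: $\PP(\Omega_X)$ has dimension $2n-1$, and a nef class of maximal numerical dimension is big. Since $X$ is simply connected, the conjecture cannot be repaired by \'etale covers or by numerically trivial twists.

The examples are given by explicit equations. We state the result for surfaces.

\begin{theorem}\label{thm:surface}
Let $L_1,\dots,L_5$ be the line bundles
$$
\sO(2,1),\quad \sO(2,1),\quad \sO(1,2),\quad \sO(1,2),\quad \sO(2,2)
$$
on $\PP^1\times\PP^1$. In the total space of $\bigoplus L_i$, with fibre coordinates $z_i$, let $X$ be defined by
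$$
z_i^2=f_i+\sum_{j=1}^5 g_{ij}z_j\qquad (i=1,\dots,5),
$$
where the $f_i\in H^0(L_i^{2})$ and $g_{ij}\in H^0(L_i^2\otimes L_j^{-1})$ are very general. Then $X$ is a smooth simply connected projective surface with ample canonical bundle and
$$
c_1^2(X)=c_2(X)=2304 .
$$
Its cotangent bundle is nef, and $H^0(X,S^m\Omega_X)=0$ for all $m>0$.
\end{theorem}

So if the inequality in Bogomolov's theorem is relaxed to $c_1^2\geq c_2$, one loses not only bigness but the existence of even one symmetric differential.

Our examples are very general members of their families, and we do not know if they can be defined over a number field. Being simply connected, they do not decide Esnault's question whether an infinite fundamental group forces symmetric differentials, cf.\ \cite{BKT13}.

\subsection{Strategy of the proof}
The standard way of proving that a cotangent bundle is nef is to write down many symmetric differentials on a special member of a family \cite{BD18,Xie18}. This seems incompatible with statement c). The way out is to specialise to a \emph{reducible} variety: nefness can be checked on each component separately, whereas a section has to match along the intersections.

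Let us explain this for surfaces. We degenerate $X$ to a union of four surfaces. Each of them is a finite cover of $\PP^1\times\PP^1$, and the double curves lie over the toric boundary. Its logarithmic cotangent bundle therefore fits into an exact sequence
$$
0\to\sO^{\oplus 2}\to\Omega(\log D)\to M\to 0,
$$
where $M$ is a line bundle on the ramification curve. We arrange that $M$ has degree zero, which makes $\Omega(\log D)$ nef. We also arrange that $M$ is not torsion. Then, as in Zariski's classical examples \cite{Zar62}, there are only the obvious sections, namely the polynomials in two logarithmic forms
$$
\frac{dx}{\sqrt{p(x)}},\qquad \frac{dy}{\sqrt{q(y)}}\qquad (\deg p=\deg q=2).
$$
The main point is that the degeneration can be chosen such that neighbouring components use \emph{different} square roots. Consequently no non-zero section extends to the union, and we conclude by semicontinuity.

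Three further ingredients are classical. Our equations are natural deformations of abelian covers in the sense of Catanese and Pardini \cite{Cat84,Par91}. The limit of the cotangent bundles is the relative logarithmic cotangent bundle, cf.\ \cite{Ste76}. The freedom in choosing the limit of a line bundle is familiar from the degeneration method for planar linear systems \cite{CM98}.

\subsection{Structure of the paper}
Section \ref{sec:tools} introduces the covers that we use and a criterion for computing sections of symmetric powers. In Section \ref{sec:surface} we find a cover of $\PP^1\times\PP^1$ for which $M$ has degree zero and is not torsion. From it we build the components of the degenerate fibre in Section \ref{sec:pairs}. Section \ref{sec:deg} contains the degeneration and the proof of both theorems.

\section{Basic notations}

The ground field is $\C$, and our reference for positivity is \cite{Laz04}. From now on line bundles are written additively, and we often omit pull-backs. A property holds for a \emph{very general} point of a variety if it holds outside countably many proper closed subsets.

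For a vector bundle $\sE$ on a projective scheme $X$ we denote by $\pi:\PP(\sE)\to X$ the bundle of rank one quotients and by $\zeta$ its tautological class. The bundle $\sE$ is \emph{nef} if $\zeta$ is nef. Equivalently, for every morphism $\nu:C\to X$ from a smooth projective curve, every quotient line bundle of $\nu^*\sE$ has non-negative degree. The \emph{numerical dimension} of $\zeta$ is then the largest $k$ such that $\zeta^k\not\equiv 0$.

\begin{lemma}\label{lem:special}
Let $\sX\to T$ be a flat projective morphism to an irreducible variety, and let $\sE$ be a vector bundle on $\sX$. Suppose that on one fibre $\sE$ is nef and no $S^m\sE$ with $m>0$ has a non-zero section. Then the same holds on a very general fibre.
\end{lemma}

\begin{proof}
For nefness apply \cite[Prop.1.4.14]{Laz04} to $\PP(\sE)\to T$. For the sections apply the semicontinuity theorem for each $m$.
\end{proof}

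\begin{lemma}\label{lem:torsion}
Let $N$ be a non-torsion line bundle of degree zero on a smooth connected projective curve $\Gamma$. Let $\rho:Z\to\Gamma$ be a morphism from a reduced projective scheme all of whose components dominate $\Gamma$. Then $H^0(Z,\rho^*N)=0$.
\end{lemma}

\begin{proof}
A non-zero section remains non-zero on some integral curve in $Z$ dominating $\Gamma$. On the normalisation $C$ of this curve the pull-back of $N$ has degree zero, so it is trivial. Taking the norm for $C\to\Gamma$ shows that $N$ is torsion.
\end{proof}

\section{Quadratic covers and generically generated bundles}\label{sec:tools}

\subsection{Quadratic covers}

\begin{definition}
Let $L_1,\dots,L_r$ be line bundles on a scheme $Y$. Let $V$ be the total space of $\bigoplus L_i$, and let $z_i\in H^0(V,L_i)$ be the tautological sections. A \emph{quadratic cover} $\varphi:X\to Y$ is a subscheme $X\subset V$ given by equations
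$$
z_i^2=f_i+\sum_j g_{ij}z_j\qquad(i=1,\dots,r)
$$
with $f_i\in H^0(Y,2L_i)$ and $g_{ij}\in H^0(Y,2L_i-L_j)$. We call $L_i$ the \emph{class} of the coordinate $z_i$.
\end{definition}

The leading terms $z_i^2$ are pairwise coprime, so the square-free monomials in the $z_i$ form a local basis of $\varphi_*\sO_X$. Thus $\varphi$ is finite and flat of degree $2^r$, and
\begin{equation}\label{eq:push}
\varphi_*\sO_X\simeq\bigotimes_i\bigl(\sO_Y\oplus\sO_Y(-L_i)\bigr).
\end{equation}
If $Y$ is a projective manifold and the $L_i$ are nef and not numerically trivial, it follows that $X$ is connected. If $X$ and $Y$ are smooth, the normal bundle sequence of $X\subset V$ gives
\begin{equation}\label{eq:segre}
c(T_X)^{-1}=\varphi^*\Bigl(c(T_Y)^{-1}\prod_i\frac{1+2L_i}{1+L_i}\Bigr).
\end{equation}

\begin{lemma}\label{lem:pi1}
Let $X$ be a smooth quadratic cover of $Y=(\PP^1)^n$. Suppose that each $L_i$ is globally generated and $L_i\cdot L_i\not\equiv0$. Then $X$ is simply connected.
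\end{lemma}

\begin{proof}
The smooth quadratic covers with given $L_i$ are parametrised by a Zariski open subset of a vector space, so they are all diffeomorphic. We may thus take $g_{ij}=0$ and $f_i$ general. By Bertini's theorems, $X$ is then obtained from $Y$ by a sequence of double covers $Z'\to Z$, each branched along a smooth irreducible divisor $B\in|2L_i|$.

Suppose that $Z$ is simply connected. We show that $Z'$ is simply connected too. By the Lefschetz theorem we may replace $Z$ by a general complete intersection surface and $Z'$ by its preimage. Then $B$ is a smooth irreducible curve with $B^2>0$. For such a curve the kernel of $\pi_1(Z\setminus B)\to\pi_1(Z)$ is abelian \cite[Prop.3.27]{Nor83}. Hence $\pi_1(Z\setminus B)$ is generated by a meridian of $B$. The subgroup of index two is generated by the square of this meridian, which is contractible in $Z'$.
\end{proof}

\subsection{Sections of symmetric powers}

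\begin{lemma}\label{lem:filtration}
Let $X$ be a connected projective manifold of dimension $n$, and let
$$
0\to\C^n\otimes\sO_X\to\sE\to\sM\to0
$$
be an exact sequence with $\sE$ locally free of rank $n$. Suppose that
\begin{enumerate}
\item for every $r$, the locus where the fibre of $\sM$ has dimension at least $r$ has codimension at least $r$;
\item $H^0(X,S^j\sM)=0$ for all $j>0$.
\end{enumerate}
Then $H^0(X,S^m\sE)=S^m\C^n$ for all $m$.
\end{lemma}

\begin{proof}
Let $\mathcal I\subset\Sym\sE$ be the ideal generated by the $n$ given sections, so that $\Sym\sE/\mathcal I=\Sym\sM$. By a) the subscheme $\Spec\Sym\sM$ has codimension $n$ in the manifold $\Spec\Sym\sE$. Hence the $n$ sections form a regular sequence along it, and
$$
\mathcal I^k/\mathcal I^{k+1}\simeq S^k\C^n\otimes\Sym\sM .
$$
In degree $m$ we obtain a filtration of $S^m\sE$ whose smallest term is $S^m\C^n\otimes\sO_X$. The other graded pieces are $S^k\C^n\otimes S^{m-k}\sM$ with $k<m$, and by b) they have no non-zero sections.
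\end{proof}

\section{A cover of degree eight}\label{sec:surface}

\subsection{The ramification curve}

\begin{setup}\label{setup:surface}
Let $x,y$ be affine coordinates on $\PP^1\times\PP^1$ and set $H=\sO(1,1)$. We identify sections of $kH$ with polynomials of degree at most $k$ in each variable. Let $\Sigma$ be the vector space of tuples
$$
s=(a,\tilde a,b,\tilde b,f,g,h),
$$
where $a,\tilde a\in\C[x]$ and $b,\tilde b\in\C[y]$ have degree at most one, and $f,g,h\in H^0(2H)$. We consider $a,\tilde a,b,\tilde b$ as sections of $H$. In particular $a,\tilde a$ vanish on $y=\infty$, and $b,\tilde b$ vanish on $x=\infty$.

Let $V$ be the total space of $H^{\oplus3}$, with coordinates $u,v,w$. To $s\in\Sigma$ we attach the quadratic cover $S\subset V$ given by
\begin{equation}\label{eq:S}
u^2-2aw=f,\qquad v^2-2bw=g,\qquad w^2-2\tilde au-2\tilde bv=h .
\end{equation}
The sheaf
$$
M:=\Omega_{S/\PP^1\times\PP^1}
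$$
is locally generated by $du,dv,dw$, and the relations are the rows of
$$
J=\begin{pmatrix}u&0&-a\\0&v&-b\\-\tilde a&-\tilde b&w\end{pmatrix}.
$$
The ramification divisor $R\in|3H|$ is cut out on $S$ by
$$
\det J=uvw-b\tilde b\,u-a\tilde a\,v .
$$
Denote by $D_x,D_y\subset S$ the scheme-theoretic preimages of $x=\infty$ and $y=\infty$. We say that $s$ is \emph{admissible} if $S$ is smooth, the curves $D_x$, $D_y$, $R$ are smooth, and $D_x$ is transverse to $D_y$ and to $R$. This is a Zariski open condition on $s$.
\end{setup}

\begin{lemma}\label{lem:bertini}
Fix $a,\tilde a,b,\tilde b$ of degree exactly one, and fix finitely many smooth locally closed subvarieties of $V$. For general $(f,g,h)$ the parameter $s$ is admissible and $S$ is transverse to these subvarieties. In particular $S$ avoids those of dimension at most two.
\end{lemma}

\begin{proof}
Since $2H$ is globally generated, the total space of the family of the surfaces $S$, as $(f,g,h)$ varies, is smooth over $V$. By generic smoothness a general $S$ is smooth and transverse to any given smooth subvariety. This also gives the conditions on $D_x$ and $D_y$. It remains to check that the hypersurface $\{\det J=0\}\subset V$ and its scheme-theoretic intersection with $x=\infty$ are smooth outside sets of dimension at most two.

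The derivatives of $\det J$ with respect to $u,v,w$ are
$$
vw-b\tilde b,\qquad uw-a\tilde a,\qquad uv .
$$
Over a point of $\PP^1\times\PP^1$ where $a\tilde ab\tilde b\neq0$ they have no common zero. Over any other point their common zeros have dimension at most one. So outside a set of dimension at most two the hypersurface is smooth over $\PP^1\times\PP^1$, which proves both claims.
\end{proof}

\begin{lemma}\label{lem:degree}
Let $s$ be admissible. Then $R$ is irreducible, $x$ and $y$ are non-constant on $R$, and $K_R=4H|_R$. The sheaf $M$ is a line bundle of degree zero on $R$. If the subschemes $Z,\tilde Z\subset R$ defined by the ideals
$$
(uv,\ \tilde bu,\ \tilde av)\qquad\text{and}\qquad(uv,\ bu,\ av)
$$
are finite, then $2M\simeq\sO_R(Z-\tilde Z)$.
\end{lemma}

\begin{proof}
The surface $S$ is connected by \eqref{eq:push}, and $R$ is a smooth ample divisor. So $R$ is irreducible and not contained in a fibre of $x$ or $y$. We have $K_S=-2H+R=H$, hence $K_R=4H|_R$.

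Set $N=M\otimes\sO_S(H)$, and let $\tilde N$ be the sheaf defined in the same way by the transpose of $J$. Both are cokernels of injective maps
$$
\sO_S(-H)^{\oplus3}\to\sO_S^{\oplus3},
$$
so $\chi(N)=\chi(\tilde N)$. As $R$ is smooth, $J$ has rank two at each point of $R$. Thus $N$ and $\tilde N$ are line bundles on $R$ of the same degree. On $R$ we have the exact sequence
$$
0\to\sO_R(-\tilde N-H)\to\sO_R(-H)^{\oplus3}\to\sO_R^{\oplus3}\to N\to0 .
$$
Taking determinants gives $N+\tilde N=2H|_R$. Hence
$$
2M=N-\tilde N,
$$
and $\deg M=0$. Finally consider the third basis vector of $\sO_S^{\oplus 3}$ as a section of $N$. The ideal of its zero scheme is the Fitting ideal of the quotient of $N$ by this section. It is generated by the $2\times2$ minors of the first two columns of $J$, so the zero scheme is $Z$. The same computation for $\tilde N$ gives $\tilde Z$.
\end{proof}

\subsection{The line bundle $M$ is not torsion}
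If $J$ is symmetric, then $2M$ is trivial, as one expects from the theory of determinantal representations \cite{Bea00}. We perturb this situation to first order.

\begin{proposition}\label{prop:nontorsion}
For very general $s\in\Sigma$ the line bundle $M$ is not torsion.
\end{proposition}

\begin{proof}
Fix $m>0$. The locus where $2mM$ is trivial is closed in the irreducible variety of admissible parameters, so it suffices to find one point outside it. Take
$$
a=x,\qquad\tilde a=x-\epsilon,\qquad b=\tilde b=y,
$$
and choose $(f,g,h)$ general for $\epsilon=0$. By Lemma \ref{lem:bertini} we get admissible parameters for all $\epsilon$ in a small disc. We write $S_\epsilon,R_\epsilon,M_\epsilon,Z_\epsilon,\tilde Z_\epsilon$ for the corresponding objects.

\emph{Step 1. A divisor representing $2M_\epsilon$.} By Lemma \ref{lem:bertini} we may assume that $S_0$ avoids the surface $\{x=y=v=0\}\subset V$ and is transverse to the threefold $\{x=u=0\}$. We may also assume that it meets this threefold only at points where
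$$
y\neq\infty,\qquad v\neq0,\qquad vw\neq y^2 .
$$
By \eqref{eq:S} there are eight intersection points $P_1,\dots,P_8$, four over each root of $f(0,y)$. They are exactly the points of $Z_0=\tilde Z_0$ with $x=0$.

For small $\epsilon$, the functions $x,u$ are local coordinates on $S_\epsilon$ near $P_l$. There $R_\epsilon$ has the equation
$$
u\,(vw-y^2)=x(x-\epsilon)\,v ,
$$
so $x$ is a local coordinate on $R_\epsilon$. Since $v$ is a unit, the ideal of $Z_\epsilon$ in $R_\epsilon$ is $(u,x-\epsilon)=(x-\epsilon)$, and that of $\tilde Z_\epsilon$ is $(u,x)=(x)$. Denote these two reduced points by $P_l(\epsilon)$ and $\tilde P_l(\epsilon)$. In particular $Z_\epsilon$ and $\tilde Z_\epsilon$ are proper subschemes of the irreducible curve $R_\epsilon$, hence finite.

Outside $x\in\{0,\epsilon\}$ the function $\tilde a/a$ is a unit, so there $Z_\epsilon$ and $\tilde Z_\epsilon$ coincide. By properness, their points with $x\in\{0,\epsilon\}$ are close to the $P_l$. Lemma \ref{lem:degree} now gives
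$$
2M_\epsilon\simeq\sO_{R_\epsilon}\Bigl(\sum_{l=1}^8\bigl(P_l(\epsilon)-\tilde P_l(\epsilon)\bigr)\Bigr).
$$

\emph{Step 2. The Abel--Jacobi map.} The class of $2M_\epsilon$ in the Jacobian of $R_\epsilon$ is represented by the linear form
$$
\lambda_\epsilon:H^0(R_\epsilon,K_{R_\epsilon})\to\C,\qquad
\omega\mapsto\sum_{l=1}^8\int_{\tilde P_l(\epsilon)}^{P_l(\epsilon)}\omega ,
$$
where we integrate along the segment from $x=0$ to $x=\epsilon$. These forms define a holomorphic section of a vector bundle over the disc. It vanishes at $\epsilon=0$, and its derivative there is
\begin{equation}\label{eq:derivative}
\omega\mapsto\sum_{l=1}^8\frac{\omega}{dx}(P_l).
\end{equation}
We claim that \eqref{eq:derivative} is not zero. Say $P_1,\dots,P_4$ lie over the first root of $f(0,y)$. There is a section of $H$ on $\PP^1\times\PP^1$ vanishing at $P_5,\dots,P_8$ but not at $P_1$. The sections of $H$ on $V$ include $u,v,w$, so they separate points. Thus for each $l=2,3,4$ one of them vanishes at $P_l$ but not at $P_1$. The product of these four sections restricts to a section of $4H|_{R_0}=K_{R_0}$ which vanishes at $P_2,\dots,P_8$ but not at $P_1$. This proves the claim.

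Hence for small $\epsilon\neq0$ the vector $m\lambda_\epsilon$ is non-zero, and it tends to zero with $\epsilon$. The period lattices vary continuously, so their non-zero elements stay uniformly away from zero. Therefore $m\lambda_\epsilon$ is not a period for small $\epsilon\neq0$, i.e.\ $2mM_\epsilon$ is not trivial.
\end{proof}

\section{Logarithmic pairs with nef cotangent bundle}\label{sec:pairs}

We now construct the components of the degenerate fibre. For $n=2$ each of them is just a base change of the surface $S$.

\begin{setup}\label{setup:pair}
Let $n\geq2$, and let $x_1,\dots,x_n$ be affine coordinates on $(\PP^1)^n$. A \emph{local datum} consists of $s_2,\dots,s_n\in\Sigma$ and polynomials $p_1,\dots,p_n$ in one variable of degree at most two.

For $k\geq 2$ let $S_k,R_k,M_k$ be attached to $s_k$ as in Setup \ref{setup:surface}, with $(x,y)=(x_1,x_k)$. For $k\geq1$ let $C_k\to\PP^1$ be the double cover obtained by adjoining $\sqrt{p_k(x_k)}$ as a coordinate of class $\sO(1)$. We set
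$$
W=S_2\times_{\PP^1}\dots\times_{\PP^1}S_n,\qquad G=C_1\times\dots\times C_n,\qquad
X=W\times_{(\PP^1)^n}G,
$$
where the first fibre product is taken with respect to $x_1$. Then $X$ is a quadratic cover of $(\PP^1)^n$, and it is connected by \eqref{eq:push}. Let $D_k\subset X$ be the scheme-theoretic preimage of $x_k=\infty$, and set $D=\sum D_k$.

If $s_k$ is admissible, let $\Theta_k$ be the finite set of critical values of $x_1$ on $S_k$, on $R_k$ and on the curve $D_y\subset S_k$. By admissibility $\infty\notin\Theta_k$.
\end{setup}

\begin{lemma}\label{lem:general}
A very general local datum has the following properties.
\begin{enumerate}
\item Each $s_k$ is admissible and $M_k$ is not torsion.
\item The sets $\Theta_2,\dots,\Theta_n$ are pairwise disjoint.
\item Each $p_k$ has two distinct roots, $X$ is smooth, and the $D_k$ are smooth and meet transversally.
\end{enumerate}
\end{lemma}

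\begin{proof}
Statement a) is Lemma \ref{lem:bertini} together with Proposition \ref{prop:nontorsion}. The other two conditions are Zariski open, so we only have to show that they can be satisfied. Translations of $x$ act on $\Sigma$ and translate the critical values, which gives b).

Assume b). Over any point of $\PP^1$, all but at most one of the pairs $(S_k,D_y)$ are locally products over $\PP^1$. Hence $W$ is smooth, and the divisors $x_k=\infty$ on $W$ are smooth and transverse. By Bertini's theorem this remains true if we add two general fibres of each $x_k$. Taking these as the zeros of $p_k$ gives c).
\end{proof}

For such a datum, $C_k$ is a smooth rational curve with two points over $x_k=\infty$. The form
$$
\xi_k:=\frac{dx_k}{\sqrt{p_k(x_k)}}
$$
has simple poles at these two points and has no other zeros or poles.

\begin{proposition}\label{prop:pair}
For a very general local datum the bundle $\Omega_X(\log D)$ is nef, and
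$$
\bigoplus_{m\geq0}H^0\bigl(X,S^m\Omega_X(\log D)\bigr)=\C[\xi_1,\dots,\xi_n].
$$
\end{proposition}

\begin{proof}
The forms $\xi_k$ trivialise the logarithmic cotangent bundle of $G$. By Lemma \ref{lem:general},c), local equations of the boundary components of $G$ are part of a coordinate system on $X$. So the cokernel of the pull-back of logarithmic forms is $\Omega_{X/G}$, and we get an exact sequence
\begin{equation}\label{eq:main}
0\to\sO_X^{\oplus n}\xrightarrow{(\xi_1,\dots,\xi_n)}\Omega_X(\log D)\to\sM=\bigoplus_{k=2}^n\sM_k\to0 .
\end{equation}
Here $\sM_k$ is the pull-back of $M_k$, a line bundle on the preimage of $R_k$.

\emph{Nefness.} Let $\nu:C\to X$ be a morphism from a smooth projective curve, and let $Q$ be a quotient line bundle of $\nu^*\Omega_X(\log D)$. If some $\xi_k$ has non-zero image in $Q$, then $\deg Q\geq0$. Otherwise there is a non-zero map $\nu^*\sM_k\to Q$ for some $k$. Then $\nu^*\sM_k$ is not a torsion sheaf, so $C$ maps to $R_k$. By Lemma \ref{lem:degree}, $\nu^*\sM_k$ is a line bundle of degree zero. Again $\deg Q\geq0$.

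\emph{Sections.} We check the hypotheses of Lemma \ref{lem:filtration} for \eqref{eq:main}. For a non-empty subset $T\subset\{2,\dots,n\}$ let $R_T\subset X$ be the scheme-theoretic intersection of the preimages of the $R_k$ with $k\in T$. Let $\Gamma_T$ be the fibre product of these curves $R_k$ over $\PP^1$. It is smooth by Lemma \ref{lem:general},b). Each $(x_1)_*\sO_{R_k}$ is the sum of $\sO_{\PP^1}$ and of line bundles of negative degree. The same then holds for their tensor product, so $\Gamma_T$ is connected.

By construction there is a finite flat morphism
$$
R_T\to\Gamma_T\times(\PP^1)^{n-1-|T|}.
$$
It is the fibre product of the pull-backs of the covers $S_k$ for $k\notin T$ and of all the $C_k$. The coordinates $x_1$ and $x_k$ with $k\in T$ are non-constant on $\Gamma_T$, so this morphism is generically \'etale. Hence $R_T$ is reduced of pure codimension $|T|$, and all its components dominate $\Gamma_T$. In particular hypothesis a) of Lemma \ref{lem:filtration} holds.

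For $j>0$ the sheaf $S^j\sM$ is a direct sum of pull-backs to the schemes $R_T$ of line bundles
$$
N=\sum_{k\in T}j_kM_k\in\mathrm{Pic}^0(\Gamma_T),\qquad j_k>0 .
$$
By Lemma \ref{lem:torsion} it remains to see that $N$ is not torsion. This is clear if $|T|=1$. Otherwise choose $k\in T$, set $\Gamma'=\Gamma_{T\setminus\{k\}}$, and write $N=j_kM_k+N'$ with $N'\in\mathrm{Pic}^0(\Gamma')$. The norm of $N'$ for $\Gamma'\to\PP^1$ has degree zero, so it is trivial. Norms commute with base change. Hence the norm of $N$ for
$$
\Gamma_T=R_k\times_{\PP^1}\Gamma'\to R_k
$$
is a positive multiple of $M_k$, which is not torsion.
\end{proof}

\section{The degeneration}\label{sec:deg}

\subsection{The family}

\begin{setup}\label{setup:line}
Consider the degeneration of $\PP^1$ given by
$$
\sL=\{\beta_0\beta_1=t\,\alpha_0\alpha_1\}\subset
\PP^1_{(\alpha_0:\beta_0)}\times\PP^1_{(\alpha_1:\beta_1)}\times\A^1_t .
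$$
Its fibre over $t=0$ is the union of the two lines $\ell_i=\{\beta_{1-i}=0\}$, $i=0,1$. On $\ell_i$ we use the affine coordinate $\alpha_i/\beta_i$, so that the node is the point at infinity.

Let $A_i$ be the pull-back of $\sO(1)$ from the $i$-th factor, and set $A=A_0+A_1$. On a fibre with $t\neq0$ both $A_i$ restrict to $\sO(1)$. On $\ell_i$ the bundle $A_i$ is $\sO(1)$, and we trivialise $A_{1-i}$ by $\alpha_{1-i}$. We will use the following sections on $\sL$:
\begin{align*}
e_i&=\beta_i/\alpha_{1-i}=t\alpha_i/\beta_{1-i}&&\text{of }A_i-A_{1-i},\\
\tilde e_i&=\beta_i\alpha_{1-i}^2&&\text{of }A_i+2A_{1-i},\\
e&=\beta_0\alpha_1+\beta_1\alpha_0&&\text{of }A .
\end{align*}
The two expressions for $e_i$ show that it is regular. On $\ell_i$ each of $e_i,\tilde e_i,e$ restricts to $\beta_i$, which is the polynomial $1$ considered as a section of $\sO(1)$. The sections $e_i$ and $\tilde e_i$ vanish identically on $\ell_{1-i}$.

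On $\sL\times_{\A^1}\sL$ we keep this notation for the first factor, and we write $B_j,B,e'_j,\tilde e'_j,e'$ for the objects coming from the second factor.
\end{setup}

\begin{construction}\label{construction}
We define two types of quadratic covers of $\sL\times_{\A^1}\sL$. The indices $i,j$ run through $\{0,1\}$.

A cover of \emph{type I} has five coordinates: $u_j$ of class $A+B_j$, $v_i$ of class $A_i+B$, and $w$ of class $A+B$. Its equations are
\begin{gather*}
u_j^2-2a_je_j'\,w=f_j,\qquad v_i^2-2b_ie_i\,w=g_i,\\
w^2-2\sum_j\tilde a_j\tilde e'_j\,u_j-2\sum_i\tilde b_i\tilde e_i\,v_i=h .
\end{gather*}
Here $a_j,\tilde a_j$ are sections of $A$ and $b_i,\tilde b_i$ are sections of $B$, while $f_j$, $g_i$, $h$ are sections of $2A+2B_j$, $2A_i+2B$, $2A+2B$ respectively.

A cover of \emph{type II} has four coordinates, the pair $u_0,u_1$ being replaced by a single coordinate $u$ of class $A+B$. Its equations are
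\begin{gather*}
u^2-2ae'\,w=f,\qquad v_i^2-2b_ie_i\,w=g_i,\\
w^2-2\tilde ae'\,u-2\sum_i\tilde b_i\tilde e_i\,v_i=h,
\end{gather*}
where $a,\tilde a$ are sections of $A$ and $f$ is a section of $2A+2B$.

In both cases the coefficients are multihomogeneous polynomials, independent of $t$, and we choose them very generally. Let $\sX_2$ be of type I, let $\sX_3,\dots,\sX_n$ be of type II, and form the fibre product over the first factor:
$$
\varphi:\sX=\sX_2\times_\sL\dots\times_\sL\sX_n\longrightarrow
\sY=\sL\times_{\A^1}\dots\times_{\A^1}\sL\qquad(n\text{ factors}).
$$
This is a quadratic cover, so $\sX\to\A^1$ is flat and projective. We denote its fibres by $X_t$.
\end{construction}

\subsection{The central fibre}
The components of the central fibre of $\sY$ are
$$
Y_I=\ell_{i_1}\times\dots\times\ell_{i_n}\simeq(\PP^1)^n,\qquad I=(i_1,\dots,i_n)\in\{0,1\}^n .
$$
We set $X_I=\varphi^{-1}(Y_I)$.

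\begin{lemma}\label{lem:components}
Each $X_I\to Y_I$ is the cover attached in Setup \ref{setup:pair} to a very general local datum. The polynomials $p_1^I,\dots,p_n^I$ of these data have the following properties.
\begin{enumerate}
\item If $I'$ differs from $I$ exactly in the first entry, then $p_k^I/p_k^{I'}$ is non-constant for every $k\geq2$.
\item If $I''$ differs from $I$ exactly in the second entry, then $p_1^I/p_1^{I''}$ is non-constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Restrict a cover of type I to $\ell_i\times\ell_j$, with affine coordinates $x,y$. The sections $e_{1-i},\tilde e_{1-i},e'_{1-j},\tilde e'_{1-j}$ vanish there, so the system decouples. The coordinates $u_j,v_i,w$ have class $H$ and satisfy equations of the form \eqref{eq:S}. The coordinates $u_{1-j}$ and $v_{1-i}$ have classes $\sO(1,0)$ and $\sO(0,1)$, and they satisfy
$$
u_{1-j}^2=f_{1-j}|_{\ell_i\times\ell_j}\in\C[x],\qquad
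v_{1-i}^2=g_{1-i}|_{\ell_i\times\ell_j}\in\C[y].
$$
For type II the same holds with $u$ in place of $u_j$ and without $u_{1-j}$.

Thus $X_I$ is of the form in Setup \ref{setup:pair}. The polynomial $p_1^I$ is the restriction of the coefficient $f_{1-i_2}$ of $\sX_2$. For $k\geq2$, the polynomial $p_k^I$ is the restriction of the coefficient $g_{1-i_1}$ of $\sX_k$.

Different entries of the local datum are restrictions of different coefficients, and each restriction map is surjective. So the local datum is a surjective linear function of the coefficients, and it is very general. In a) and b) the two polynomials also come from different coefficients, so they are not proportional.
\end{proof}

Let $\omega_k$ be the pull-back to $\sY$ of the relative dualising sheaf of the $k$-th factor $\sL\to\A^1$, and set $\sW=\bigoplus_k\omega_k$. There is a natural map $\Omega_{\sY/\A^1}\to\sW$, which is an isomorphism over $t\neq0$. The restriction $\sW|_{Y_I}$ is the bundle of forms on $Y_I$ with logarithmic poles along the divisors $x_k=\infty$. We define $\sE$ as the push-out of
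$$
\Omega_{\sX/\A^1}\longleftarrow\varphi^*\Omega_{\sY/\A^1}\longrightarrow\varphi^*\sW .
$$

\begin{lemma}\label{lem:bundle}
There is a Zariski open neighbourhood $U$ of $0\in\A^1$ over which $\sE$ is locally free of rank $n$. For $t\in U\setminus\{0\}$ the fibre $X_t$ is smooth and $\sE|_{X_t}=\Omega_{X_t}$. Moreover
$$
\sE|_{X_I}=\Omega_{X_I}(\log D)\qquad\text{for all } I .
$$
\end{lemma}

\begin{proof}
The equality $\sE|_{X_t}=\Omega_{X_t}$ is clear for all $t\neq0$.

The kernel of the surjection $\Omega_{\sX/\A^1}|_{X_I}\to\Omega_{X_I}$ is generated by the differentials of the equations of $Y_I$ in $\sY$. These differentials map to zero in $\sW|_{Y_I}$. Hence $\sE|_{X_I}$ is the push-out of
$$
\Omega_{X_I}\longleftarrow\varphi^*\Omega_{Y_I}\longrightarrow\varphi^*(\sW|_{Y_I}).
$$
Near a given point, set $\tau_k=1/x_k$ for those $k$ such that $x_k=\infty$ at this point. The push-out is obtained from $\Omega_{X_I}$ by adjoining generators $\delta_k$ with the relations $\tau_k\delta_k=d\tau_k$. By Lemma \ref{lem:general},c) the $\tau_k$ are part of a coordinate system on $X_I$, so this sheaf is $\Omega_{X_I}(\log D)$.

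In particular the fibres of $\sE$ have dimension $n$ along $X_0$. By semicontinuity and properness they have dimension at most $n$ over a neighbourhood $U$ of $0$. For $t\in U\setminus\{0\}$ the scheme $X_t$ has pure dimension $n$, so it is smooth and the fibres of $\sE$ have dimension exactly $n$. Finally $\sX$ is reduced, since it is flat over $\A^1$ with reduced generic fibre. So $\sE$ is locally free over $U$.
\end{proof}

We come to the key statement.

\begin{proposition}\label{prop:central}
The bundle $\sE|_{X_0}$ is nef, and $H^0(X_0,S^m\sE)=0$ for all $m>0$.
\end{proposition}

\begin{proof}
Nefness can be checked on the components, so it follows from Proposition \ref{prop:pair} and the two preceding lemmas.

Let $\sigma\in H^0(X_0,S^m\sE)$. The central fibre of $\sY$ is reduced and $\varphi$ is flat, so $\sO_{X_0}\to\prod_I\sO_{X_I}$ is injective. It is thus enough to show that $\sigma|_{X_I}=0$ for each $I$. By Proposition \ref{prop:pair} we have
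$$
\sigma|_{X_I}=\sum_{|\mu|=m}c^I_\mu\,(\xi^I_1)^{\mu_1}\cdots(\xi^I_n)^{\mu_n},
\qquad c_\mu^I\in\C,\quad \xi_k^I=\frac{dx_k}{\sqrt{p_k^I(x_k)}} .
$$

\emph{The wall $x_1=\infty$.} Let $I'$ be as in Lemma \ref{lem:components},a), and let $F$ be an irreducible component of $X_I\cap X_{I'}$. The functions $x_2,\dots,x_n$ are algebraically independent on $F$. Since $D_1\subset X_I$ is reduced, $\varphi$ is \'etale at the generic point of $F$. There we have
$$
\sE=\varphi^*\omega_1\oplus\dots\oplus\varphi^*\omega_n ,
$$
and both $\xi_k^I$ and $\xi_k^{I'}$ generate the restriction of the $k$-th summand to $F$. So $\xi_k^{I'}|_F=\rho_k\,\xi_k^I|_F$ for non-zero rational functions $\rho_k$ on $F$.

The forms $\xi_1^I$ and $\xi_1^{I'}$ have constant residues along $F$, so $\rho_1$ is constant. For $k\geq2$ we have $\rho_k^2=p_k^I(x_k)/p_k^{I'}(x_k)$. Comparing the coefficients in the two expressions for $\sigma|_F$ and squaring, we obtain
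$$
(c_\mu^I)^2=(c_\mu^{I'})^2\,\rho_1^{2\mu_1}\prod_{k=2}^n\Bigl(\frac{p_k^I(x_k)}{p_k^{I'}(x_k)}\Bigr)^{\mu_k}.
$$
By Lemma \ref{lem:components},a) the product is non-constant unless $\mu_2=\dots=\mu_n=0$. Hence $c^I_\mu=0$ for all other $\mu$. Since $I$ was arbitrary, we have
$$
\sigma|_{X_I}=c^I(\xi_1^I)^m\qquad\text{for all }I .
$$

\emph{The wall $x_2=\infty$.} Let $I''$ be as in Lemma \ref{lem:components},b). The same comparison on a component of $X_I\cap X_{I''}$ gives
$$
(c^I)^2=(c^{I''})^2\Bigl(\frac{p_1^I(x_1)}{p_1^{I''}(x_1)}\Bigr)^m .
$$
The last factor is non-constant because $m>0$. Thus $c^I=0$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X=X_t$ for a very general $t\in U$. By Lemma \ref{lem:bundle} it is smooth. By Proposition \ref{prop:central} and Lemma \ref{lem:special}, the bundle $\Omega_X$ is nef and $H^0(X,S^m\Omega_X)=0$ for all $m>0$.

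The manifold $X$ is a quadratic cover $\varphi:X\to(\PP^1)^n$. Let $H_k$ be the pull-back of $\sO(1)$ from the $k$-th factor. The classes of the coordinates are
\begin{align*}
&2H_1+H_2\ \text{(twice)},\quad H_1+2H_2\ \text{(twice)},\quad 2H_1+2H_2&&\text{for }\sX_2,\\
&H_1+2H_k\ \text{(twice)},\quad 2H_1+2H_k\ \text{(twice)}&&\text{for }\sX_k,\ k\geq3 .
\end{align*}
Hence $X$ is simply connected by Lemma \ref{lem:pi1}. The products of the factors $(1+2L)/(1+L)$ over these two lists are
\begin{align*}
1+8H_1+8H_2+28H_1H_2&=\frac{1+6H_1+6H_2}{(1-2H_1)(1-2H_2)},\\
1+6H_1+8H_k+12H_1H_k&=\frac{1+6H_1+6H_k}{1-2H_k}.
\end{align*}
Since $c(T_{(\PP^1)^n})^{-1}=\prod_k(1-2H_k)$, formula \eqref{eq:segre} yields
\begin{equation}\label{eq:final}
\sum_{i\geq0}\pi_*\zeta^{\,n-1+i}=c(T_X)^{-1}=\varphi^*\prod_{k=2}^n(1+6H_1+6H_k).
\end{equation}
The term of degree one is
$$
K_X=6\,\varphi^*\bigl((n-1)H_1+H_2+\dots+H_n\bigr),
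$$
which is ample. The term of degree $n$ vanishes, so $\zeta^{2n-1}=0$. The term of degree $n-1$ gives
$$
\zeta^{2n-2}\cdot\pi^*\varphi^*H_1=6^{n-1}\deg\varphi>0 .
$$
Thus $\zeta$ has numerical dimension $2n-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
For $n=2$ the surface just constructed is a smooth member of the family in the statement. By Lemma \ref{lem:special}, applied to the relative cotangent bundle over the open set of smooth members, a very general member has nef cotangent bundle and no non-zero symmetric differentials. It is simply connected by Lemma \ref{lem:pi1}. By \eqref{eq:final} we have $K_X=\varphi^*\sO(6,6)$ and $c_1^2-c_2=\zeta^3=0$. Since $\deg\varphi=32$, we obtain $c_1^2=c_2=32\cdot72=2304$.
\end{proof}

\end{document}
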